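# Projective representations and spin characters of the infinite mapping class group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be the inductive limit of the mapping class groups of surfaces with one boundary component. We classify the spin (= projective) characters of $\Gamma$ that do not vanish at one explicit product of four Dehn twists. They are exactly the normalized partition functions, on open books, of the unitary three-dimensional topological quantum field theories whose state space on the sphere is a line. No finite-dimensionality is assumed; it is part of the conclusion. As a consequence, every non-trivial spin character has modulus at most $1/\sqrt2$ at a nonseparating Dehn twist, and this bound is sharp.

**Table of Contents**

Part I. Spin characters given by unitary field theories

1. Representation group of the infinite mapping class group
2. Character formula for a unitary field theory

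Part II. Field theories given by spin characters

3. Limits of slides
4. Projections attached to handlebodies
5. Construction of the field theory
6. Consequences and summary

**Introduction.** Thoma [22] determined the characters of $\mathfrak S_\infty$, Nazarov [18] its spin characters, and Hirai and Hora [11] the spin characters of $G(m,1,\infty)$. The programme of [11] makes sense for any inductive limit group: pass to the representation group, test extremality by factorisability, and list the characters of each spin type. For reflection groups the Schur multiplier is finite, and the list comes from limits of irreducible characters of finite groups.

We take up this programme for the infinite mapping class group $\Gamma$. Its Schur multiplier is $\mathbf Z$, and there is no list of irreducible characters from which to take limits. Its best known projective representations come from outside group theory, namely from topological quantum field theories (= TQFTs). We show that a single non-vanishing condition forces a character to be of this origin.

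Let $\widetilde\Gamma$ be the representation group (universal central extension) of $\Gamma$. A *trace* is a normalized positive-definite class function, and a *character* is an extremal trace. A *spin character* of $\Gamma$ is a character of $\widetilde\Gamma$; ordinary characters are included. Let $c_1,\dots,c_4$ bound a four-holed sphere with connected complement, and put
$$\Theta:=t_{c_1}t_{c_2}^{-1}t_{c_3}t_{c_4}^{-1},$$
where $t_c$ is the canonical lift of the Dehn twist about $c$ (§1.2). All such elements are conjugate. We call a unitary TQFT $Z$ *connected* if $\dim Z(S^2)=1$.

**Main Theorem.** *For a connected unitary TQFT $Z$, put $D:=Z(S^3)^{-1}$ and*
$$\chi_Z(g):=D^{1-2n}\,Z\big(O(g)\big), \tag{0.1}$$
*where $g$ is supported in the surface $\Sigma_n$ of genus $n$, and $O(g)$ is the open book with page $\Sigma_n$ and monodromy $g$. Then $Z\mapsto\chi_Z$ is a bijection from the set of partition functions of connected unitary TQFTs onto the set of spin characters $\chi$ of $\Gamma$ with $\chi(\Theta)\ne0$.*

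Part I shows that (0.1) is a character. Part II proves the converse, and its main points are the following.

(1) In every finite factor representation, slides of a handle along receding loops converge weakly to a projection (Proposition 3.1).

(2) The number $\chi(\Theta)$ is the trace of the product of two such projections (Corollary 3.2).

(3) If this number is non-zero, each handlebody gives a projection that compresses group elements to scalars, and these scalars determine $\chi$ (Proposition 4.2, Theorem 4.3).

(4) The scalars form a reflection positive invariant of closed 3-manifolds, and hence come from a TQFT (§5).

The characters vanishing at $\Theta$ are not classified here. Section 6 gives examples of them, the consequences of the Main Theorem, and a comparison with preceding works.

# Part I. Spin characters given by unitary field theories

## 1. Representation group of the infinite mapping class group

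**1.1. Surfaces and handlebodies.** Attach 1-handles to a half-space, the $i$-th with feet at $(i,\pm\frac12)$ for $i\ge1$. Let $\Sigma_\infty$ be the boundary surface. For an interval $A$ of positive integers, let $\Sigma_A$ be the part of $\Sigma_\infty$ over the rectangle $[\min A-\frac13,\max A+\frac13]\times[-1,1]$. Let $\Gamma_A$ be its mapping class group relative to the boundary. We write $\Sigma_n,\Gamma_n$ when $A=[1,n]$, and put $\Gamma:=\bigcup_n\Gamma_n$.

Closing $\Sigma_n$ by a *base disc* gives a surface $\widehat\Sigma_n$ bounding a handlebody $\mathsf H_n$. Let $\mathcal H_n\subset\Gamma_n$ consist of the classes that extend over $\mathsf H_n$, and put $\mathcal H:=\bigcup_n\mathcal H_n$.

A *meridian* is a nonseparating curve bounding a disc in the handlebody. A *cut system* of $\mathsf H_n$ is a set of $n$ disjoint meridians in $\Sigma_n$ with connected complement. Let $\alpha_i,\beta_i$ be the standard meridian and longitude of the $i$-th handle. The classes $[\alpha_i]$ span a Lagrangian $\lambda$ in real homology. The Dehn twist about $c$ is denoted by $T_c$.

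We use freely the lantern relation, the Birman exact sequence and the change of coordinates principle [6]. By the last, two orientation-preserving embeddings of a compact surface in $\Sigma_\infty$, both with connected complement, differ by an element of $\Gamma$.

**1.2. Extended cobordisms and the representation group.** We use the extended cobordism category $\mathsf{Cob}$ of Walker and Turaev [23, Ch. IV, §9], [9]. An object is a closed oriented surface with a Lagrangian in its homology. A morphism is an oriented cobordism $W$ with an integer *weight* $a$. Composition is given by
$$(W',a')(W,a)=\big(W'W,\ a+a'+\mu(\lambda_W,\lambda_0,\lambda_{W'})\big).$$
Here $\mu$ is the Maslov index and $\lambda_0$ is the Lagrangian of the middle surface. The Lagrangians $\lambda_W,\lambda_{W'}$ are induced on that surface from the outer ends.

The index $\mu$ is alternating and additive under orthogonal sums. In particular, composing with $\mathsf H_n$, or creating or compressing a standard handle, produces no Maslov term.

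The category is symmetric monoidal under disjoint union. Orientation reversal gives an involution $(W,a)^*=(\overline W,-a)$. The bent cylinder $r:\emptyset\to\overline X\sqcup X$ of weight $0$, and its composite $\bar r$ with the symmetry, satisfy the conjugate (zigzag) equations. We put $\operatorname{tr}x:=r^*(1\sqcup x)r$ for an endomorphism $x$ of $X$.

A *unitary TQFT* is a symmetric monoidal $*$-functor $Z$ from $\mathsf{Cob}$ to finite-dimensional Hilbert spaces. Its *partition function* is its restriction to closed manifolds. Raising the weight by one multiplies $Z$ by a constant $\kappa$ of modulus one. If $Z$ is connected, the ball gives a basis of $Z(S^2)$, and so
$$Z(S^3)=D^{-1}>0,\qquad Z(S^1\times S^2)=1,\qquad Z(M\# N)=D\,Z(M)Z(N). \tag{1.1}$$
Unspecified weights are $0$.

The weighted mapping cylinders $C(f,a)$ of $\widehat\Sigma_n$ define a group law on $G_n:=\Gamma_n\times\mathbf Z$:
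$$(f,a)(f',a')=\big(ff',\ a+a'+\mu(f'\lambda,\lambda,f^{-1}\lambda)\big). \tag{1.2}$$
The union $G:=\bigcup_nG_n$ is a central extension of $\Gamma$ by $\langle z\rangle$, where $z=(1,1)$. Let $G_A$ be the preimage of $\Gamma_A$, and put $G_{>n}:=\bigcup_NG_{(n,N]}$.

**Lemma 1.1.**

(i) *The map $h\mapsto(h,0)$ embeds $\mathcal H$ in $G$, and $h(f,a)h'=(hfh',a)$ for $h,h'\in\mathcal H$. Hence a relation $fhf^{-1}=h'$ in $\Gamma$ with $h,h'\in\mathcal H$ also holds in $G$.*

(ii) *An element supported outside $\Sigma_A$ commutes with $G_A$, and weights add in the product.*

(iii) *There are unique lifts $t_c$ of the nonseparating twists with $t:=t_{\alpha_1}=(T_{\alpha_1},0)$ and $gt_cg^{-1}=t_{g(c)}$. For a meridian, $t_c=(T_c,0)$. Moreover $t_{\beta_1}=(T_{\beta_1},\varsigma)$, with a fixed sign $\varsigma=\pm1$.*

*Proof.* The Maslov term in (1.2) vanishes when $f$ or $f'$ preserves $\lambda$. This gives (i). For (ii), split homology into $H_1(\Sigma_A)$ and its orthogonal complement. On each summand one of the two factors is the identity.

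By (i), the stabilizer of $\alpha_1$ centralizes $t$. So $t_c$ is well defined, and has weight $0$ for meridians. Take $w\in\Gamma_1$ with $w(\alpha_1)=\beta_1$. In the relation $t_{\beta_1}(w,0)=(w,0)t$, the only Maslov term is that of three distinct lines in a plane, which is $\pm1$. □

By (ii), an embedding $\phi:\Sigma_n\to\Sigma_\infty$ induces a homomorphism $\phi_*:G_n\to G$, namely conjugation by any mapping class extending $\phi$.

It is known that $\Gamma$ is perfect, that $H_2(\Gamma)=\mathbf Z$, and that the class of $G$ is four times a generator ([10], [16], [9]). Thus $\widetilde\Gamma=[G,G]$, and
$$G=\widetilde\Gamma\,\langle z\rangle,\qquad\widetilde\Gamma\cap\langle z\rangle=\langle z^4\rangle .$$
The lantern relation among seven meridians shows that $t\in\widetilde\Gamma$. A character of $G$ restricts to a character of $\widetilde\Gamma$. A character $\chi$ of $\widetilde\Gamma$ has four extensions to characters of $G$, one for each root $\kappa=\chi(z)$ of $\kappa^4=\chi(z^4)$.

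**1.3. Criterion for extremality.** A trace $\chi$ of $G$ generates a finite von Neumann algebra $\mathcal M$, with a faithful normal trace $\tau$ extending $\chi$. We write $g$ also for its image in $\mathcal M$. The trace $\chi$ is a character exactly when $\mathcal M$ is a factor.

**Lemma 1.2.**

(i) *Let $\mathcal M$ be a factor, and let $(x_k)$ be a bounded sequence in $\mathcal M$ with $\tau(x_k)=c$. If each $g\in G$ commutes with $x_k$ for large $k$, then $x_k\to c$ weakly.*

(ii) *A trace $\chi$ is a character if and only if*
$$\chi(gg')=\chi(g)\chi(g')\qquad(g\in G_n,\ g'\in G_{>n},\ n\ge1). \tag{1.3}$$

*Proof.* (i) Every weak cluster point is central and has trace $c$.

(ii) If $\mathcal M$ is a factor, conjugate $g'$ to infinity by elements of $G_{>n}$ and apply (i). Conversely assume (1.3), and let $g_k\in G_{>k}$ be conjugates of $g$. Then $g_k\to\chi(g)$ weakly. A central element $x$ therefore satisfies $\tau(xg)=\tau(xg_k)\to\tau(x)\chi(g)$ for every $g$, and so is a scalar. □

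## 2. Character formula for a unitary field theory

**2.1. Heegaard splittings.** For $g=(f,a)\in G_n$, put $M_n(g):=\mathsf H_n^*\,C(g)\,\mathsf H_n$. This is the closed manifold with Heegaard gluing map $f$, and it has weight $a$. For $h,h'\in\mathcal H_n$ and $g'\in G_{(n,N]}\cong G_{N-n}$, we have
$$\begin{gathered}M_n(hgh')=M_n(g),\qquad M_N(gg')=M_n(g)\,\#\,M_{N-n}(g'),\\ M_1(1)=S^1\times S^2,\qquad M_1(T_{\beta_1},0)=S^3.\end{gathered} \tag{2.1}$$

Let $Z$ be a connected unitary TQFT, and put
$$\langle g\rangle_Z:=D^{1-n}Z(M_n(g)).$$
By (1.1) and (2.1), this function is independent of $n$, is $\mathcal H$-bi-invariant, and satisfies (1.3). It is positive-definite, being the normalized diagonal coefficient of the vector $Z(\mathsf H_n)$.

**2.2. Open books.** Call $\phi:\Sigma_n\to\Sigma_N$ a *product embedding* if $\mathsf H_N$ is obtained from $\Sigma_n\times[0,1]$ by attaching 1-handles away from the top face, with $\phi(x)=(x,1)$.

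Two product embeddings into $\Sigma_N$ differ by an element of $\mathcal H_N$. Up to isotopy, product embeddings are preserved by enlarging $N$, by restriction to $\Sigma_m\subset\Sigma_n$, by precomposition with $\Gamma_n$, and by boundary sums.

For $N=2n$ we put
$$O(g):=M_{2n}(\phi_*g).$$
The underlying manifold is the open book of $g$, with the usual Heegaard splitting along two pages. This also specifies the weight in (0.1).

A product embedding carries $\alpha_1$ to a curve that meets some meridian exactly once. Every such curve is $\mathcal H$-equivalent to $\beta_1$. Hence
$$\phi_*t\ \text{ is conjugate to }\ t_{\beta_1}\ \text{ under }\mathcal H. \tag{2.2}$$

**Theorem 2.1.** *The function $\chi_Z(g)=\langle\phi_*g\rangle_Z$ is a character of $G$, with*
$$\chi_Z(t)=\kappa^{\varsigma}D^{-1},\qquad|\chi_Z(\Theta)|=D^{-2}.$$
*Its restriction to $\widetilde\Gamma$ determines the partition function of $Z$.*

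*Proof.* By the properties above, $\chi_Z$ is independent of $\phi$ and of $n$, and it is positive-definite. It is a class function because $\phi_*(fgf^{-1})=(\phi\circ f)_*g$. Taking for $\phi$ a boundary sum gives (1.3), so $\chi_Z$ is a character. The value at $t$ follows from (2.2) and Lemma 1.1 (iii).

The open book whose page is the four-holed sphere and whose monodromy is $\Theta$ is a circle bundle over $S^2$. Its Euler number is $1-1+1-1=0$, so it is $S^1\times S^2$. Enlarging the page to $\Sigma_n$ adds $2n-3$ bands, and each band adds a summand $S^1\times S^2$. Thus $|\chi_Z(\Theta)|=D^{1-2n}D^{2n-3}=D^{-2}$.

Finally, $\chi_Z(t)$ determines $\kappa$ and $D$. So the restriction to $\widetilde\Gamma$ determines $Z(O(g))$ for every $g\in G$. Every closed connected oriented 3-manifold is an open book with connected binding [17], which proves the last assertion. □

# Part II. Field theories given by spin characters

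In §§3–5, $\chi$ is a character of $G$ and $(\mathcal M,\tau)$ is its finite factor.

## 3. Limits of slides

**3.1. Slides.** Let $\gamma$ be a meridian, with its two sides labelled $+$ and $-$. Cut along $\gamma$ and cap the $+$ boundary circle with a disc. Let $\Pi^+(\gamma)\subset\Gamma$ be the image of the corresponding disc-pushing group. It is generated by $T_\gamma$ and by pushes along any generators of the fundamental group of the capped surface. Define $\Pi^-(\gamma)$ in the same way.

These groups slide a foot of a 1-handle, so they lie in $\mathcal H\subset G$. By Lemma 1.1 (i),
$$g\,\Pi^\pm(\gamma)\,g^{-1}=\Pi^\pm(g\gamma)\quad\text{in }G,\quad\text{whenever }g\gamma\text{ is also a meridian.} \tag{3.1}$$

A *lasso* on the $+$ side consists of a simple closed curve $\delta$ in the cut surface, called its *loop*, and an arc joining the $+$ side of $\gamma$ to $\delta$. Its neighbourhood is a pair of pants bounded by $\gamma$, $\delta$ and the band sum $\gamma\#\delta$. Its *slide* is
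$$u=T_{\gamma\#\delta}\,T_\delta^{-1}\,T_\gamma^{-1}\in\Pi^+(\gamma).$$
We call the lasso *free* if $\gamma\cup\delta$ does not separate. We need three facts.

**(L1)** The slides of free lassos are conjugate in $G$. This follows from change of coordinates and Lemma 1.1 (i).

**(L2)** If two lassos on the same side are disjoint, the product of their slides is the slide of a lasso whose loop is a band sum $\delta\#\delta'$ of their loops. Indeed, the lantern relation reads
$$T_{\gamma\#\delta}\,T_{\gamma\#\delta'}\,T_{\delta\#\delta'}=T_\gamma\, T_\delta\, T_{\delta'}\,T_{\gamma\#\delta\#\delta'} .$$
The order of the two slides decides which of the two arcs of $\gamma$ the band of $\delta\#\delta'$ follows.

**(L3)** Let a curve $c$ be disjoint from $\gamma$ and from the arc, and let it cross the loop once. Then $u(c)$ is the band sum of $c$ with $\gamma$ along an arc following the lasso.

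**3.2. The limit projection.** Take $\gamma=\alpha_1$, with its $+$ side towards the foot $(1,-\frac12)$. A *tail lasso* is a lasso of the following form. Its arc leaves $\Sigma_1$ downwards, runs to the right below the strip $|y|\le1$, and enters some $\Sigma_{(1,N]}$ from below. It remains there, and its loop is a nonseparating curve in $\Sigma_{(1,N]}$. All tail slides are conjugate under $G_{>1}$.

For $k\ge2$, let $u_k^+$ be the slide of the tail lasso that runs directly to $\alpha_k$. These lassos can be drawn pairwise disjoint. Define $u_k^-$ symmetrically, using the $-$ side and arcs above the strip.

Let $P^\pm\in\mathcal M$ be the projection onto the vectors fixed by $\Pi^\pm(\alpha_1)$.

**Proposition 3.1.** *We have $u_k^\pm\to P^\pm$ weakly as $k\to\infty$.*

*Proof.* We treat $u_k:=u_k^+$; the other side is symmetric.

*Step 1: convergence.* Let $E$ be the trace-preserving expectation onto the commutant of $G_{>1}$ in $\mathcal M$. All tail slides $u$ have the same image $P:=E(u)$. Each element of $G_{>1}$ commutes with $u_k$ for large $k$. So every weak cluster point of $(u_k)$ lies in that commutant, and equals its own expectation $P$. Thus $u_k\to P$.

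*Step 2: $P$ is a projection.* By (L2), either $u_ku_l$ is a tail slide for all $k<l$, or $u_lu_k$ is. Apply $E$, let $l\to\infty$, and then let $k\to\infty$. This gives $P^2=P$. An idempotent contraction is an orthogonal projection.

*Step 3: slides fixing $P$.* A unitary $v$ with $\tau(vP)=\tau(P)$ satisfies $vP=P$. For a tail slide $u$ we have $\tau(uP)=\tau(E(u)P)=\tau(P)$, so $uP=P$.

Let $u_0$ be the slide of the lasso in $\Sigma_1$ whose arc runs straight between the two feet and whose loop is parallel to the $-$ side of $\alpha_1$. By (L2), $u_0u_k$ is the slide of a free lasso. By (L1),
$$\tau(u_0P)=\lim_k\chi(u_0u_k)=\chi(u_2)=\tau(P).$$
Hence $u_0P=P$.

*Step 4: the twist fixes $P$.* Let $u$ be the slide of a tail lasso with loop $\beta_2$ and with arc disjoint from $\alpha_2$. By (L3), the meridian $c:=u(\alpha_2)$ is the band sum $\alpha_1\#\alpha_2$ belonging to a tail lasso with loop $\alpha_2$. Since $t_{\alpha_2}$ commutes with $P$,
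$$t_cP=u\,t_{\alpha_2}u^{-1}P=t_{\alpha_2}P .$$
Step 3 also gives $t_ct_{\alpha_2}^{-1}t^{-1}P=P$. The three twists commute, so $tP=P$.

*Step 5: conclusion.* The group $\Pi^+(\alpha_1)$ is generated by $t$, $u_0$ and the tail slides. Therefore $P\le P^+$. Since $P$ is a weak limit of elements of this group, $PP^+=P^+$. Thus $P=P^+$. □

**Corollary 3.2.** *The projections $P^+$ and $P^-$ commute, and*
$$\tau(P^\pm)=|\chi(t)|^2,\qquad\tau(P^+P^-)=\chi(\Theta).$$

*Proof.* The element $u_k^\pm t=t_{\alpha_1\#\alpha_k}t_{\alpha_k}^{-1}$ is conjugate to $t_{\alpha_1}t_{\alpha_2}^{-1}$. By (1.3) its trace is $|\chi(t)|^2$. Letting $k\to\infty$ gives the first formula.

For $k\ne l$, the pairs of pants of $u_k^+$ and $u_l^-$ meet only along $\alpha_1$. So the two slides commute. The union of the pants is a four-holed sphere with connected complement, and $u_k^+u_l^-t^2$ is conjugate to $\Theta$. Let $l\to\infty$ and then $k\to\infty$. □

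## 4. Projections attached to handlebodies

From now until the end of §5, we assume $\chi(\Theta)\neq0$. By Corollary 3.2, $\chi(t)\ne0$ as well.

**4.1. The group generated by slides.** Let $\nu:\mathcal H_n\to\{\pm1\}$ be the determinant of the action on $\lambda$. Let $\mathcal K_n$ be generated by the elements of the groups $\Pi^\pm(\alpha_i)$, $i\le n$, that are supported in $\Sigma_n$. These elements act unipotently on homology, so $\mathcal K_n\subset\ker\nu$.

The half-twist $\sigma:=(T_{\alpha_1}T_{\beta_1}T_{\alpha_1})^2$ of the first handle lies in $\mathcal H_1$, and $\nu(\sigma)=-1$.

**Lemma 4.1.** *The group $\mathcal K_n$ is transitive on cut systems of $\mathsf H_n$, and $\mathcal K_n=\ker\nu$.*

*Proof.* Any two cut systems are joined by isotopies and handleslides avoiding the base disc [20, Proposition 2.4 and proof of Proposition 7.1]. By (L3), a handleslide of $\alpha_i$ over $\alpha_j$ is effected by an element of $\mathcal K_n$: slide a foot of $\alpha_j$ along a loop that crosses $\alpha_i$ once and misses the other curves. A handleslide of the system $k(\alpha_1),\dots,k(\alpha_n)$, with $k\in\mathcal K_n$, is then effected by an element of $k\mathcal K_nk^{-1}=\mathcal K_n$. Transitivity follows by induction.

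Let $h\in\ker\nu$. After multiplication by an element of $\mathcal K_n$, it preserves the set $\{\alpha_i\}$. It then induces a signed permutation of determinant $1$.

Let $\alpha_{ij}$ bound a pair of pants with $\alpha_i$ and $\alpha_j$, disjoint from the other curves. The three handleslides
$$(\alpha_i,\alpha_j)\to(\alpha_{ij},\alpha_j)\to(\alpha_{ij},\alpha_i)\to(\alpha_j,\alpha_i)$$
give an element of $\mathcal K_n$ that exchanges $\alpha_i$ and $\alpha_j$ and fixes the other oriented curves. Having determinant $1$, it acts as a quarter-turn in the $(i,j)$-plane. Such quarter-turns generate all signed permutations of determinant $1$.

So we may assume that $h$ fixes every oriented $\alpha_i$. Then $h$ comes from the mapping class group of a disc with $2n$ holes. That group is generated by twists about the holes and slides of one hole around another, and these all lie in $\mathcal K_n$. □

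**4.2. Compression to scalars.** For a meridian $\gamma$, let $e(\gamma)$ be the projection onto the vectors fixed by both $\Pi^+(\gamma)$ and $\Pi^-(\gamma)$. Thus $e(\alpha_1)=P^+P^-$. By (3.1),
$$g\,e(\gamma)\,g^{-1}=e(g\gamma)\quad\text{whenever }g\gamma\text{ is a meridian.} \tag{4.1}$$

For $j\ge2$, the slides $u_k^\pm$ with $k>j$ fix $\alpha_j$. Hence $e(\alpha_1)$ commutes with $e(\alpha_j)$. By conjugation, all the $e(\alpha_i)$ commute. Put
$$e_n:=e(\alpha_1)\cdots e(\alpha_n).$$
The number $\tau(e_{n-1}e(\alpha_k))$ is independent of $k\ge n$. So Lemma 1.2 (i) gives $\tau(e_n)=\chi(\Theta)^n>0$.

The group $\mathcal K_n$ fixes the range of $e_n$ pointwise. By Lemma 4.1 and (4.1),
$$e_n=e(m_1)\cdots e(m_n)\quad\text{for every cut system }\{m_j\}\text{ of }\mathsf H_n. \tag{4.2}$$
In particular $\mathcal H_n$ commutes with $e_n$.

**Proposition 4.2.** *There is a normalized positive-definite function $\langle\cdot\rangle$ on $G$ such that*
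$$e_n\,g\,e_n=\langle g\rangle\,e_n\qquad(g\in G_n).$$
*It satisfies (1.3). Moreover $\langle hgh'\rangle=\epsilon(h)\epsilon(h')\langle g\rangle$ for $h,h'\in\mathcal H$, where $\epsilon$ is either $1$ or $\nu$.*

*Proof.* Choose $w\in\mathcal H_{2n}$ exchanging $\Sigma_{[1,n]}$ with $\Sigma_{(n,2n]}$, together with their standard meridians. After composing with $\sigma$ if necessary, $\nu(w)=1$. Then $we_{2n}=e_{2n}$ by Lemma 4.1.

Put $x:=e_nge_n$, $x':=wxw^{-1}$ and $e':=we_nw^{-1}$. Then
$$x\,e'=e_{2n}\,g\,e_{2n}=e_{2n}\,wgw^{-1}\,e_{2n}=e_n\,x'.$$
Conjugate this identity by elements of $\mathcal H\cap G_{>n}$ that move the second block of handles to infinity. They fix $x$ and $e_n$. By Lemma 1.2 (i), the conjugates of $e'$ and $x'$ tend weakly to $\tau(e_n)$ and $\tau(x)$. Therefore
$$\tau(e_n)\,x=\tau(x)\,e_n ,$$
and $x$ is a scalar multiple of $e_n$.

The scalar $\langle g\rangle=\tau(e_nge_n)/\tau(e_n)$ is positive-definite in $g$. It is independent of $n$, because $e(\alpha_{n+1})$ commutes with $G_n$. If $g\in G_n$ and $g'\in G_{(n,N]}$, then $e_Ngg'e_N=\langle g\rangle\,e_Ng'e_N$, which gives (1.3).

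Finally, $he_n=\langle h\rangle e_n$ for $h\in\mathcal H_n$. So $\langle\cdot\rangle$ restricts on $\mathcal H$ to a homomorphism $\epsilon$, which is trivial on $\ker\nu$. □

**4.3. Recovering the character.**

**Theorem 4.3.** *For $g\in G_n$ and any product embedding $\phi$, we have $\chi(g)=\langle\phi_*g\rangle$.*

*Proof.* We may take $\phi:\Sigma_n\to\Sigma_{2n}$. Let $a_1,\dots,a_{2n}$ be disjoint arcs cutting $\Sigma_n$ into a disc. The boundaries $m_j$ of the discs $a_j\times[0,1]$ form a cut system of $\mathsf H_{2n}$.

Let $U$ be the union of $\phi(\Sigma_n)$ with thin annuli around the $m_j$. Its complement in $\widehat\Sigma_{2n}$ is a disc, which we may assume contains the base disc. So $U$ has connected boundary. Abstractly, $U$ is $\Sigma_n$ with a band joining the two ends of each $a_j$.

Fix $K\geq 2$ and take $K$ disjoint copies of $\Sigma_n$. For each $j$, join the end of $a_j$ in each copy to the beginning of $a_j$ in the next copy by a band, cyclically and respecting orientations. In the resulting surface $Y$, the $K$ copies of $a_j$ close up to one curve $m_j'$. These curves are disjoint. The $k$-th copy of $\Sigma_n$, together with thin annuli around the $m_j'$, is a copy $U_k$ of $U$.

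Embed $Y$ in $\Sigma_\infty$. By change of coordinates we may assume that $U_1=U$, so that $m_j'=m_j$. By change of coordinates again, the identification $U\to U_k$ extends to an element $w_k\in G$.

Each $w_k$ preserves every $m_j$. By (4.1) and (4.2), it commutes with $e_{2n}$. Thus the elements $g_k:=w_k(\phi_*g)w_k^{-1}$ satisfy
$$\tau(e_{2n}\,g_k)=\tau(e_{2n})\,\langle\phi_*g\rangle\qquad(1\le k\le K). \tag{4.3}$$

On the other hand, the $g_k$ are supported in disjoint subsurfaces with connected boundary. By (1.3), $\tau(g_kg_l^{-1})=|\chi(g)|^2$ for $k\neq l$. Hence
$$\Big\|\frac1K\sum_kg_k-\chi(g)\Big\|_2^2\le\frac1K .$$
Average (4.3) over $k$ and let $K\to\infty$. □

**Lemma 4.4.** *Exactly one of the four extensions of $\chi|_{\widetilde\Gamma}$ to $G$ has $s:=\langle(T_{\beta_1},0)\rangle>0$. For this extension, $\epsilon=1$.*

*Proof.* By Theorem 4.3 and (2.2), $\chi(t)=\langle t_{\beta_1}\rangle=\kappa^{\varsigma}s$. So $s\ne0$, and replacing $\kappa$ by $i\kappa$ multiplies $s$ by $i^{-\varsigma}$.

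In $\Gamma_1$ we have
$$T_{\beta_1}^{-1}=T_{\alpha_1}^2\,T_{\beta_1}\,T_{\alpha_1}\sigma^{-1}T_{\alpha_1}.$$
Since $(T_{\beta_1},0)^{-1}=(T_{\beta_1}^{-1},0)$, Proposition 4.2 gives $\bar s=\epsilon(\sigma)s$. Therefore $s/|s|$ is a fourth root of unity, and exactly one choice of $\kappa$ makes $s$ positive. For that choice $\epsilon(\sigma)=1$. □

We fix this extension and put $D:=1/s$.

## 5. Construction of the field theory

**5.1. The partition function.** Every closed connected extended 3-manifold has the form $M_n(g)$. Put
$$Z\big(M_n(g)\big):=D^{\,n-1}\langle g\rangle . \tag{5.1}$$

**Proposition 5.1.** *The number (5.1) depends only on the extended manifold. It satisfies (1.1) and $Z(M^*)=\overline{Z(M)}$. Raising the weight by one multiplies it by $\kappa$.*

*Proof.* By the Reidemeister–Singer theorem [21], two Heegaard splittings of an oriented manifold become equivalent after stabilizations. Equivalence replaces $g$ by $hgh'$ with $h,h'\in\mathcal H_n$, which does not change $\langle g\rangle$. Stabilization replaces $n$ by $n+1$ and $g$ by $g\,(T_{\beta_{n+1}},0)$. It multiplies (5.1) by $Ds=1$. Neither operation changes the weight.

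The other assertions follow from (2.1), from Proposition 4.2, and from $M_n(g)^*=M_n(g^{-1})$. □

Extend $Z$ multiplicatively to all closed extended manifolds, with $Z(\emptyset,1)=\kappa$.

**5.2. Reflection positivity.**

**Proposition 5.2.** *For any morphisms $W_1,\dots,W_r:\emptyset\to X$ in $\mathsf{Cob}$, the matrix $\big(Z(W_j^*W_i)\big)$ is positive semidefinite.*

*Proof.* *Case 1: $X=\widehat\Sigma_m$ and all $W_i$ are connected.* Choose Heegaard splittings of a common genus $n>m$:
$$W_i=\mathsf C\;C(g_i)\;\mathsf H_n,\qquad g_i\in G_n ,$$
where $\mathsf C$ compresses the handles $m+1,\dots,n$.

Put $N:=m+K(n-m)$ with $K\ge2$. Divide the handles $m+1,\dots,N$ into blocks $A_1,\dots,A_K$ of length $n-m$. Choose $h_p\in\mathcal H_N$, fixing $\Sigma_m$, that carries the block $A_1$ to $A_p$ along a path below the other blocks. Then $g_{i,p}:=h_pg_ih_p^{-1}$ is supported away from every block other than $A_p$.

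Let $p\ne q$, and consider
$$M_N(g_{j,q}^{-1}g_{i,p})=\mathsf H_N^*\,C(g_{j,q})^*\,C(g_{i,p})\,\mathsf H_N .$$
The creation of the handles $A_q$ can be postponed until after $C(g_{i,p})$. The compression of the handles $A_p$ can be performed before $C(g_{j,q})^*$, and also before the creation of $A_q$. None of these interchanges alters the weight. Each handle in the remaining blocks is created and compressed untouched. Hence
$$M_N(g_{j,q}^{-1}g_{i,p})=(W_j^*W_i)\ \#\ (S^1\times S^2)^{\#(K-2)(n-m)} .$$
By (5.1) and (1.1),
$$\langle g_{j,q}^{-1}g_{i,p}\rangle=D^{1+m-2n}\,Z(W_j^*W_i)\qquad(p\ne q).$$

For complex numbers $c_i$, positive-definiteness now gives
$$0\le\frac1{K^2}\sum_{i,j,p,q}c_i\bar c_j\,\langle g_{j,q}^{-1}g_{i,p}\rangle=D^{1+m-2n}\sum_{i,j}c_i\bar c_j\,Z(W_j^*W_i)+O(1/K).$$
Let $K\to\infty$.

*Case 2: general $X$ and $W_i$.* The case $X=\emptyset$ follows from multiplicativity. A cylinder changing the Lagrangian is unitary in $\mathsf{Cob}$. So we may take $X$ to be a disjoint union of $k\ge1$ standard surfaces.

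Let $B:X\to\widehat\Sigma_m$ join the components by $k-1$ one-handles. Then $(BW_j)^*(BW_i)$ is obtained from $W_j^*W_i$ by $k-1$ operations, with no change of weight. Each operation either forms the connected sum of two components or adds a summand $S^1\times S^2$ to one component. By (1.1), each multiplies $Z$ by $D$.

Every $BW_i$ is the union of a connected manifold with boundary $\widehat\Sigma_m$ and some closed components. The closed components contribute scalar factors, so Case 1 applies. □

**5.3. Passage to Hilbert spaces.** We use the theorem of Doplicher and Roberts [4, §2 and Theorem 6.1] in the following form.

*Let $\mathsf T$ be a symmetric $C^*$-tensor category with $\operatorname{End}(\mathbf 1)=\mathbf C$. Suppose every object has a solution $(r,\bar r)$ of the conjugate equations in which $\bar r$ is $r$ followed by the symmetry. Then $\mathsf T$ admits a symmetric monoidal $*$-functor to finite-dimensional Hilbert spaces.*

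Here one first adjoins direct sums and subobjects, which preserves the hypothesis.

**Proposition 5.3.** *The function $Z$ is the partition function of a connected unitary TQFT.*

*Proof.* Take complex linear combinations of the morphisms of $\mathsf{Cob}$. Divide out those $x$ for which $Z(\operatorname{tr}(yx))=0$ for all $y$. They form a tensor $*$-ideal. The quotient $\mathsf T$ has $\operatorname{End}(\emptyset)=\mathbf C$, the identification being given by $Z$.

Bending a cobordism identifies $\operatorname{Hom}(X,Y)$ with $\operatorname{Hom}(\emptyset,\overline X\sqcup Y)$. It turns $\operatorname{tr}(x^*x)$ into the pairing of Proposition 5.2. Hence $\operatorname{tr}(x^*x)>0$ for $x\ne0$ in $\mathsf T$.

Let $\xi_1,\dots,\xi_d\in\operatorname{Hom}(\emptyset,X)$ be orthonormal. Then $p:=\sum_i\xi_i\xi_i^*$ is a self-adjoint idempotent with $\operatorname{tr}p=d$. Since $\operatorname{tr}(1-p)\ge0$, we get $d\le\operatorname{tr}1_X$. All morphism spaces are therefore finite-dimensional. Having faithful positive traces, $\mathsf T$ is a $C^*$-category.

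The bent cylinders satisfy the hypothesis of the Doplicher–Roberts theorem. The composite $\mathsf{Cob}\to\mathsf T\to\mathsf{Hilb}$ is a unitary TQFT with partition function $Z$. It is connected because $\dim Z(S^2)=Z(S^1\times S^2)=1$. □

*Proof of the Main Theorem.* By Theorem 2.1, the map $Z\mapsto\chi_Z$ is injective on partition functions and takes values among the spin characters that do not vanish at $\Theta$. Conversely, extend such a character $\chi$ to $G$ as in Lemma 4.4, and construct $Z$ by Proposition 5.3. Then $\langle\cdot\rangle_Z=\langle\cdot\rangle$ by (5.1), and $\chi=\chi_Z$ by Theorem 4.3. □

## 6. Consequences and summary

**6.1. A bound for all spin characters.** The next theorem has no hypothesis on $\Theta$.

**Theorem 6.1.** *Every spin character $\chi\ne1$ of $\Gamma$ satisfies $|\chi(t)|\le1/\sqrt2$, and the bound is attained.*

*Proof.* Suppose $|\chi(t)|^2>\frac12$. By Corollary 3.2, the commuting projections $P^\pm$ both have trace greater than $\frac12$. So $\chi(\Theta)>0$, and §§4–5 apply. By Theorem 2.1,
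$$\tau(e_1)=\chi(\Theta)=D^{-2}=|\chi(t)|^2>\tfrac12 .$$
Put $w:=(T_{\alpha_1}T_{\beta_1}T_{\alpha_1},0)$ and $e':=we_1w^{-1}$. Then $e_1e'e_1=|\langle w\rangle|^2e_1=D^{-2}e_1$. The ranges of $e_1$ and $e'$ have a common non-zero vector, since both traces exceed $\frac12$. Hence $D=1$.

It follows that $t$ acts as a scalar. Its conjugates generate $\widetilde\Gamma$ modulo the centre, and $\widetilde\Gamma$ is perfect. So $\chi=1$.

The Reshetikhin–Turaev theory for $SU(2)$ at level $1$ is unitary and connected, and has $D=\sqrt2$ [23]. It attains the bound. □

**6.2. Finiteness, spin types and products.**

**Theorem 6.2.** *Let $\chi$ be a spin character with $\chi(\Theta)\ne0$.*

(i) *Each $G_n$ spans a finite-dimensional subalgebra of $\mathcal M$. In particular, $\mathcal M$ is hyperfinite.*

(ii) *The twist $t$ has finite order in $\mathcal M$.*

(iii) *The spin type is $\chi(z^4)=\big(\chi(t)/|\chi(t)|\big)^{4\varsigma}$, and it is a root of unity.*

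(iv) *The set of these characters is closed under products, with $\chi_Z\chi_{Z'}=\chi_{Z\otimes Z'}$.*

*Proof.* The restriction of $\chi_Z$ to $G_n$ is a coefficient of a representation on $Z(\widehat\Sigma_{2n})$. This gives (i).

Take a lantern of meridians with connected complement, having $\alpha_1$ as a boundary curve. For large $n$, the other six twists are conjugate to each other in the centralizer of $t$ in $G_n$. The lantern relation thus puts $t$ in the commutator subgroup of that centralizer. In a finite-dimensional unitary representation of $G_n$, the twist $t$ therefore has determinant $1$ on each of its eigenspaces. Its eigenvalues are roots of unity, which gives (ii).

The formula in (iii) follows from Theorem 2.1. Since $z^4\in[G_n,G_n]$ for large $n$, taking determinants shows that $\chi(z^4)$ is a root of unity. Assertion (iv) follows from (0.1). □

**6.3. Characters vanishing at $\Theta$.**

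**Note 6.3.** The hypothesis $\chi(\Theta)\ne0$ cannot be weakened to $\chi(t)\ne0$. A framing of $\Sigma_\infty$ gives the winding number cocycle $k:\Gamma\to H_1(\Sigma_\infty;\mathbf Z)$ of Chillingworth [3]. With a suitable sign convention, $k(T_c)=\operatorname{wind}(c)[c]$. Put $\omega=e^{2\pi i/3}$ and
$$\psi(g):=\int\mathbf 1_{\{\xi\circ g=\xi\}}\ \omega^{\xi(k(g))}\,d\xi ,$$
with Haar measure on $\operatorname{Hom}(H_1(\Sigma_\infty;\mathbf Z),\mathbf Z/3)$.

The cocycle identity shows that $\psi$ is a trace. It satisfies (1.3), so it is a character, and $\psi(t)=\frac13$.

Orient $c_1,\dots,c_4$ as the boundary of the four-holed sphere. Then $\Theta$ fixes $\xi$ exactly when $(-1)^{i-1}\xi(c_i)$ has a value $y$ independent of $i$. In that case the Poincaré–Hopf theorem gives $\xi(k(\Theta))=y\sum_i\operatorname{wind}(c_i)=\pm2y$. Summing over $y\in\mathbf Z/3$ yields $\psi(\Theta)=0$.

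| Values | Spin characters | Reference |
|---|---|---|
| $\chi(\Theta)\ne0$ | exactly the $\chi_Z$; here $\chi(\Theta)=\lvert\chi(t)\rvert^2=D^{-2}$ | Main Theorem |
| $\chi(\Theta)=0$, $\chi(t)\neq0$ | exist; not classified | Note 6.3 |
| $\chi(t)=0$, which forces $\chi(\Theta)=0$ | include the regular character of $\Gamma$; not classified | Corollary 3.2 |

**Table 6.4.** Spin characters of $\Gamma$.

The parameters in the first row are partition functions of TQFTs. We do not claim that each of them comes from a modular tensor category.

**6.4. Works on characters of inductive limit groups.** Lemma 1.2 (ii) is the analogue of Thoma's criterion [22], whose spin form is the criterion (EF) of [11]. Obtaining projections as weak limits of group elements is Olshanski's semigroup method [19]. Tail algebras for the infinite braid group were studied by Gohm and Köstler [8].

The characters of finitary symplectic groups over finite fields of odd characteristic were determined by Leinen and Puglisi [15]; over prime fields these groups are quotients of $\Gamma$. Recent classifications concern full groups of Cantor minimal systems [5] and invariant random subgroups of finitary linear groups [1]. We know of no earlier theorem that derives a TQFT from a character of $\Gamma$.

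**6.5. Works on field theories and mapping class groups.** Constructing 3-manifold invariants from mapping class group representations through the Reidemeister–Singer theorem goes back to Kohno [14], and was developed by Funar [7]. Juhász [12] classified three-dimensional TQFTs by algebras carrying mapping class group actions. In these works the finite-dimensional representations, the distinguished vectors and the gluing data are given in advance. Here they are derived from one class function.

Section 5.3 combines the universal construction of Blanchet, Habegger, Masbaum and Vogel [2] with positivity of the gluing pairing, as studied in [13]. Applying the Doplicher–Roberts theorem to a reflection positive partition function is also an existing idea, which we recall from work of McNamara and collaborators on factorization in physics. No novelty is claimed for that step. The determinant argument in Theorem 6.2 is the familiar one behind Vafa's theorem [24].
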